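# Hybrid Stabilization of Wave Maps and the Harmonic Map Heat Flow Using Localized Controls

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper addresses the global stabilization of wave maps and of the harmonic map heat flow from a circle into a closed Riemannian manifold $N$, with a force acting on an arbitrarily small arc. For spherical targets, continuous feedback is known to be unable to do this uniformly. We design a sampled-data hybrid feedback, with finitely many modes at bounded energy, that robustly stabilizes the whole null-homotopic class for every $N$. We then determine when the stabilization can be globally exponential. For wave maps, this is possible if and only if $\pi_1(N)$ has at most quadratic Dehn function. For the heat flow, it is possible if and only if $\pi_1(N)$ has linear filling length.

## I. INTRODUCTION

Wave maps and the harmonic map heat flow are the basic hyperbolic and parabolic evolution equations for fields with values in a manifold [1], [2]. Their control by localized forces has been studied only recently. For wave maps from a circle into a sphere, Krieger and Xiang [3] showed that localized damping gives exponential decay below the energy of a great circle. Coron, Krieger and Xiang [4] asked whether a better feedback could cross this threshold. They proved that no time-varying feedback that is Lipschitz in the state can do so uniformly, even if it acts on the whole circle. Coron and Xiang [5] found the same obstruction for the heat flow.

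For general compact targets, it was shown in [6] that homotopic wave map states can be joined by an open-loop control, in a time depending on their energy. Local damping, however, only brings solutions near closed geodesics [6]. As far as we know, two questions have remained open. Can switching remove the obstruction to global stabilization? If so, for which targets can the exponential estimate hold at all energies with the same constants?

In finite dimensions, topological obstructions are commonly overcome by hybrid feedback [7], [8], and sampling is known to provide robustness to measurement errors [9]. In attitude control and estimation, jumps are often selected by minimizing a cost over a finite set [10], [11]. We use this selection device too. The present setting has two further difficulties: the state space is not locally compact, and the force cannot act on most of the loop.

The contributions of this paper are the following:

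1) For both equations and every closed target, we give a hybrid feedback that makes the constant maps uniformly globally asymptotically stable in the null-homotopic class. Wave maps come to rest in a time independent of their energy.

2) Wave maps are globally exponentially stabilizable if and only if $\pi_1(N)$ has at most quadratic Dehn function.

3) If the control region is not dense, the heat flow is globally exponentially stabilizable if and only if $\pi_1(N)$ has linear filling length.

The necessity statements apply to all controls, whether or not they come from a feedback. Hence no other class of controllers can treat more targets.

Section II collects the background. The feedback is constructed in Section III. Sections IV and V characterize exponential stabilizability for the two equations, and Section VI gives examples. The proofs are in the Appendix.

## II. PRELIMINARY MATERIAL

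### A. Notations

Let $N\subset\mathbb R^m$ be a smooth closed connected manifold with the induced metric, and let $P_p$ be the orthogonal projection onto $T_pN$. Fix $r>0$ and a smooth compactly supported map $\Pi:\mathbb R^m\to\mathbb R^m$ with two properties. Near the closed $r$-neighborhood of $N$ it is the nearest-point projection, and on that neighborhood $\|D\Pi\|\le2$. Note that $D\Pi(p)=P_p$ for $p\in N$.

We write $\mathbb T=\mathbb R/\mathbb Z$, and $d(x)$ for the distance from $x\in\mathbb T$ to $0$. For functions of $(t,x)$, $\|\cdot\|$ is the $L^2$ norm in $x$, $\nabla=(\partial_t,\partial_x)$ and $\partial_\pm=\partial_t\pm\partial_x$. The letter $C$ denotes constants that do not depend on the state or loop under consideration.

A *contraction* of a loop $c:[0,1]\to N$ is a continuous map $H:[0,1]^2\to N$ that equals $c$ on $\{t=0\}$ and $c(0)$ on the other three sides. By smoothing, every null-homotopic Lipschitz loop has a Lipschitz contraction.

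Let $\gamma$ be a 1-Lipschitz path, and let $\sigma_0,\sigma_1$ be $H^1$ functions with values in its domain. The *slide* from $\gamma\circ\sigma_0$ to $\gamma\circ\sigma_1$ is $H(s,x)=\gamma((1-s)\sigma_0(x)+s\sigma_1(x))$. It satisfies
$$\|H_x\|\le\max\{\|\sigma_0'\|,\|\sigma_1'\|\},\qquad \|H_s\|\le\|\sigma_1-\sigma_0\|.\tag{1}$$

### B. Controlled Dynamics

Let $\omega\subset\mathbb T$ be open and nonempty. We consider
$$P_\phi(\mathcal L\phi-f)=0,\qquad \phi(t,x)\in N,\tag{2}$$
where the control $f\in L^2_{\rm loc}([0,\infty);L^2(\mathbb T))$ vanishes outside $\omega$. There are two cases.

- **(W)** Wave maps: $\mathcal L=\partial_t^2-\partial_x^2$. The state is $\phi[t]=(\phi,\phi_t)(t)\in H^1\times L^2$, and $|\phi[t]|_E^2=\|\phi_x\|^2+\|\phi_t\|^2$.
- **(H)** Heat flow: $\mathcal L=\partial_t-\partial_x^2$. The state is $\phi[t]=\phi(t)\in H^1$, and $|\phi[t]|_E^2=\|\phi_x\|^2$.

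The same notation is used for $\mathbb R^m$-valued maps and for maps with $x\in[0,1]$. A state is *admissible* if its loop lies in $N$ and, in case (W), its velocity is tangent to $N$. Let $\mathcal S$ be the set of admissible states with null-homotopic loop. As in [3]–[5], the objective is to drive the energy to zero, which is possible only from $\mathcal S$.

On a time interval $[0,T]$, let $X$ be the space of maps $u\in C_tH^1\cap C^1_tL^2$ with $\mathcal Lu\in L^2_{t,x}$ in case (W). In case (H), let $X=H^1_tL^2\cap L^2_tH^2$. In both cases, $X$ is normed by the norm of $u[0]$ plus $\|\mathcal Lu\|_{L^2_{t,x}}$. It embeds compactly in the continuous maps, because it embeds in $L^\infty_tH^1\cap H^1_tL^2$. The next lemma is standard (compare [2], [4], [5]) and holds on circles of any length.

**Lemma 1.** *(a) Multiplication by a smooth function of $(t,x)$, and composition with a smooth map, send $X$ into $X$ and are Lipschitz on bounded sets.*

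*(b) For each admissible initial state and each $f\in L^2_{t,x}$, equation (2) has a unique solution in $X$. The solution is a Lipschitz function of the initial state and of $f$ on bounded sets.*

See Appendix A for a proof.

### C. Filling Functions

The Dehn function and the filling length function are invariants of a finitely presented group; see [12], [13]. We need only the following two published facts.

- The group $\pi_1(N)$ has *at most quadratic Dehn function* if and only if every null-homotopic Lipschitz loop of length $L$ in $N$ bounds a Lipschitz disc of area at most $CL^2$ ([12]; see also [14, Sec. 1.2]).
- The group $\pi_1(N)$ has *linear filling length* if and only if every null-homotopic loop of length $L$ in $N$ has a contraction through loops of length at most $CL$ [15, Thm. E].

For short loops, both estimates always hold, by the contraction $\Pi((1-t)c+tc(0))$.

**Lemma 2.** *The following are equivalent:*

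*(a) $\pi_1(N)$ has at most quadratic Dehn function.*

*(b) Every null-homotopic $L$-Lipschitz loop bounds a Lipschitz disc $u$ with $\iint|\nabla u|^2\le CL^2$.*

*(c) Statement (b) holds with $u$ merely continuous and of class $H^1$.*

See Appendix B for a proof.

## III. HYBRID FEEDBACK DESIGN FOR ARBITRARY TARGETS

### A. Obstruction to Continuous Feedback

The degree argument of [4] extends to every target with $\pi_k(N)\neq0$ for some $k\ge2$. Suppose that the closed-loop state depends continuously on time and on the initial state. Suppose also that zero energy is preserved, and that the energy tends to zero uniformly on bounded subsets of $\mathcal S$.

View a smooth map $g:\mathbb S^k\to N$ as the family of loops $g(s,\sqrt{1-|s|^2}\,e^{2\pi ix})$, with $s$ in the unit ball of $\mathbb R^{k-1}$. The closed loop, started from rest, deforms $g$ until all these loops are short. They can then be shrunk simultaneously to their base points. Thus $g$ is homotopic to a map that factors through a ball, and $\pi_k(N)=0$. For such targets, some form of switching is therefore unavoidable.

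### B. Internal Models and Reference Trajectories

After a rotation, fix $a\in(0,1/10)$ with $\{d\le5a\}\subset\omega$. Fix smooth cutoffs $\chi(x)$ and $\zeta(t)$ with values in $[0,1]$, such that

- $\chi=0$ on $\{d\le4a\}$ and $\chi=1$ on $\{d\ge5a\}$;
- $\zeta=1$ near $t=0$ and $\zeta=0$ for $t\ge1$.

The sampling period $T\ge3$ is chosen below.

To each $z\in\mathcal S$ we attach two maps. The first, $V_z$, solves the linear equation $\mathcal LV_z=0$ on $\mathbb T$ with $V_z[0]=z$. It satisfies $|V_z[t]|_E\le|z|_E$.

The second, $W_z$, is obtained by cutting the circle at $0$ and solving (2) with $f=0$, as follows. In case (W), extend $z$ from $[0,1]$ to $\mathbb R/(T+2)\mathbb Z$ by a constant position and zero velocity. In case (H), extend it evenly to $\mathbb R/2\mathbb Z$. In both cases, restrict the solution to $[0,T]\times[0,1]$.

**Lemma 3.** *For $z\in\mathcal S$ and $t\in[0,T]$,*
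$$|W_z[t]|_E\le\min\{1,e^{1-t}\}|z|_E,\qquad \int_0^T\!\!\int_0^1e^t|\nabla W_z|^2\le2|z|_E^2 .\tag{3}$$
*In case (W), $W_z$ is constant on $[1,T]\times[0,1]$.*

See Appendix C for a proof. The size of the transients will be governed by the following geometric property. Its meaning depends on the case through $|\cdot|_E$.

**Property (F).** *There is $A$ such that every null-homotopic $L$-Lipschitz loop has a contraction $H$ with $|H[t]|_E\le AL$ for almost every $t$. In case (W), $H$ is also required to be Lipschitz.*

**Proposition 1.** *There are numbers $\epsilon_T\ge0$, with $\epsilon_T\to0$ as $T\to\infty$ and $\epsilon_T=0$ in case (W), for which the following holds. Each $y\in\mathcal S$ has an $N$-valued map $\bar\phi_y\in X$ such that*

*(a) $\bar\phi_y[0]=y$, and $\bar\phi_y=W_y$ on $\{d\ge5a\}$;*

*(b) $|\bar\phi_y[T]|_E\le\epsilon_T|y|_E$ and $|W_y[T]|_E\le\epsilon_T|y|_E$;*

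*(c) if Property (F) holds, then $\sup_t|\bar\phi_y[t]|_E\le C|y|_E$, with $C$ independent of $y$.*

*If $|y|_E=0$, then $\bar\phi_y$ is the constant map.*

See Appendix D for a proof. Gluing a free outer solution to a forced inner one was used in [5], [6] to connect steady states. Here the energy must also be controlled throughout the motion. We achieve this by stopping $W_y$ along a tilted curve, which collects the loop inside $\omega$ at a bounded cost in energy.

### C. Hybrid Feedback Design

Let $c_\chi=\|\chi'\|\ge1$. Choose $T\ge3$ with $\epsilon_T(1+c_\chi)\le1/40$; in case (W), take $T=3$. Set $\rho=r/(6T)$ and $\delta=\rho/(8c_\chi)$. Define the cost
$$\Upsilon(z,y)=\sup|W_z-W_y|+\sup|V_z-V_y|,$$
where the suprema are over $[0,T]\times[0,1]$.

By Lemma 1 and the compact embedding of $X$, each set $\{z\in\mathcal S:|z|_E\le2^k\rho\}$, $k\ge1$, is totally bounded for the pseudometric $\Upsilon$. Choose a finite subset $\mathbb Q_k$ of it that lies within $\Upsilon$-distance $\delta$ of each of its points. Define
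$$\Gamma(z)=\begin{cases}\{\text{the rest state at the point }W_z(T,0)\},&|z|_E\le\rho,\\[2pt] \operatorname*{arg\,min}_{y\in\mathbb Q_k}\Upsilon(z,y),&2^{k-1}\rho<|z|_E\le2^k\rho .\end{cases}$$
We call the first line the *local mode*. Each element of each $\mathbb Q_k$ is a further mode. For $y\in\Gamma(z)$, set
$$\Phi_{z,y}=\Pi\big(\bar\phi_y+\chi\,(W_z-W_y)+(1-\chi)\,\zeta\,(V_z-V_y)\big),\qquad \kappa_{z,y}=D\Pi(\Phi_{z,y})\,\mathcal L\Phi_{z,y}.\tag{4}$$

The controller has state $(\hat z,y,\tau)$ and is initialized with $\tau=T$. In the notation of [7], it is
$$\mathcal K:\quad\begin{cases}\dot\tau=1,\quad \hat z,\ y\text{ constant},\quad f=\kappa_{\hat z,y}(\tau,\cdot),&\tau\in[0,T],\\[2pt] \tau^+=0,\quad \hat z^+=\phi[t],\quad y^+\in\Gamma(\phi[t]),&\tau=T.\end{cases}\tag{5}$$

**Theorem 1.** *Consider (2) in either case, for any $N$ and $\omega$, with the controller (5). The control vanishes outside $\omega$, and all maximal closed-loop solutions starting at $z_0\in\mathcal S$ are complete. Moreover:*

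*(a) There is a nondecreasing function $K$ such that*
$$|\phi[t]|_E\le K(|z_0|_E)\,2^{-t/T}|z_0|_E,\qquad t\ge0.\tag{6}$$
*In case (W), $|\phi[t]|_E=0$ for $t\ge6$.*

*(b) If Property (F) holds, then $K$ can be taken constant.*

*(c) For each $R>0$, only finitely many modes are used on $\{|z|_E\le R\}$. In each mode, the control is a Lipschitz function of the sampled state with values in $L^2_{t,x}$.*

*(d) For each $R>0$, there are $\varepsilon_R,C_R>0$ with the following property. Let $|z_0|_E\le R$ and $\varepsilon\le\varepsilon_R$. Suppose that each sample is replaced by an element of $\mathcal S$ within distance $\varepsilon$ of the true state. Suppose also that a disturbance with $L^2_{t,x}$ norm at most $\varepsilon$ on each period is added to $f$. Then*
$$|\phi[t]|_E\le C_R\big(2^{-t/T}|z_0|_E+\varepsilon\big),\qquad t\ge0.$$

*Proof.* See Appendix E.

**Remark 1.** Finitely many modes suffice because $\Upsilon$ compares states only in a uniform norm. The rough part of the state need not be approximated. It is carried by $W_z$ and $V_z$, and is removed by the cutoffs in (4).

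## IV. GLOBAL EXPONENTIAL STABILIZATION OF WAVE MAPS

By Theorem 1(b), it remains to decide when Property (F) holds. Lemma 2 bounds the energy of a contraction on average in time, whereas (F) requires a bound at each time. The next result closes this gap.

**Proposition 2.** *If $\pi_1(N)$ has at most quadratic Dehn function, then Property (F) holds in case (W).*

See Appendix F for a proof.

**Remark 2.** Property (F) would follow from Lipschitz 1-connectedness of the universal cover. Whether a quadratic isoperimetric inequality implies that stronger property is raised as a question in [14], and we do not use it. As in [14], [16], our proof subdivides a loop recursively. The additional step is to contract the small loops in parallel under an energy budget, by list scheduling [17].

**Theorem 2.** *In case (W), the following are equivalent:*

*(i) $\pi_1(N)$ has at most quadratic Dehn function.*

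*(ii) The controller (5) is globally exponentially stabilizing, that is, (6) holds on $\mathcal S$ with a constant $K$.*

*(iii) There is $C$ such that each $z_0\in\mathcal S$ admits a control, possibly acting on all of $\mathbb T$, with $\int_0^\infty|\phi[t]|_E^2\,dt\le C|z_0|_E^2$.*

*Proof.* See Appendix G.

## V. GLOBAL EXPONENTIAL STABILIZATION OF THE HEAT FLOW

The energy of the heat flow does not involve the velocity. The part of the loop inside $\omega$ may therefore move arbitrarily fast, and the relevant invariant is length rather than area.

**Theorem 3.** *In case (H), assume that $\bar\omega\ne\mathbb T$. The following are equivalent:*

*(i) $\pi_1(N)$ has linear filling length.*

*(ii) The controller (5) is globally exponentially stabilizing, that is, (6) holds on $\mathcal S$ with a constant $K$.*

*(iii) There are $C,\beta>0$ such that each $z_0\in\mathcal S$ admits a control vanishing outside $\omega$ with $|\phi[t]|_E\le Ce^{-\beta t}|z_0|_E$ for all $t\ge0$.*

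*Proof.* See Appendix H.

**Remark 3.** Neither criterion depends on the metric of $N$ or on the size of $\omega$. In particular, neither is affected by the presence of stable contractible closed geodesics.

## VI. EXAMPLES

The facts about groups used here can be found in [12], [13]. In case (H), we assume that $\bar\omega\ne\mathbb T$.

1) Both equations are globally exponentially stabilizable when $\pi_1(N)$ is finite, abelian, hyperbolic or CAT(0). This covers all simply connected targets, all closed surfaces and $SO(n)$, with any metric.

2) Let $N$ be the three-dimensional Heisenberg nilmanifold. Its fundamental group has cubic Dehn function and linear filling length. The heat flow into $N$ is globally exponentially stabilizable, but wave maps into $N$ are not.

3) Linear filling length implies an at most exponential Dehn function, and hence a solvable word problem. Every finitely presented group is the fundamental group of a closed four-manifold. There are therefore four-manifolds for which neither equation is globally exponentially stabilizable, although Theorem 1(a) still applies.

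## VII. CONCLUSIONS

A hybrid feedback has been shown to stabilize wave maps and the harmonic map heat flow from a circle, globally in the null-homotopic class and for every closed target. Global exponential stabilizability has been characterized by the Dehn function in the first case and by the filling length in the second. The controller stores a sample of the full state, and the sets $\mathbb Q_k$ are obtained by compactness. It remains open whether the same conclusions can be reached with measurements in $\omega$ only, or with a controller whose only memory is a timer and a discrete mode.

## APPENDIX

### A. Proof of Lemma 1

Let $B(u,v)=\partial_+u\otimes\partial_-v$ in case (W) and $B(u,v)=-u_x\otimes v_x$ in case (H).

In case (W), integration along characteristics gives $|\partial_\pm u|(t,x)\le g_\pm(x\pm t)$, with $\|g_\pm\|\le\sqrt2|u[0]|_E+\|\mathcal Lu\|_{L^1_tL^2}$. In case (H), interpolation gives $u_x\in L^\infty_tL^2\cap L^4_tL^\infty$. In both cases,
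$$\|B(u,v)\|_{L^2_{t,x}}\le C\|u\|_X\|v\|_X .$$
Part (a) follows from this estimate and the identity $\mathcal LG(u)=DG(u)\mathcal Lu+D^2G(u)B(u,u)$.

An $N$-valued map $\phi\in X$ solves (2) if and only if
$$\mathcal L\phi=D^2\Pi(\phi)B(\phi,\phi)+D\Pi(\phi)f.\tag{7}$$
Consider a short interval of length $h$. In case (W), measure $\mathcal Lu$ in $L^1_tL^2$, which gains a factor $h^{1/2}$. In case (H), the bilinear estimate gains a factor $h^{1/4}$, and $\sup|u-u(0)|\le Ch^{1/4}\|u\|_X$. The contraction principle then gives existence, uniqueness and Lipschitz dependence for (7), on an interval determined by the energy and by $\|f\|_{L^2_{t,x}}$.

To see that the solution stays in $N$, put $\nu=\phi-\Pi(\phi)$ and $P=P_{\Pi(\phi)}$. While $\phi$ is near $N$, the vector $\mathcal L\nu=D\Pi(\phi)(f-\mathcal L\phi)$ is tangent, so $\mathcal L\nu=P\mathcal L\nu$. Applying $\mathcal L$ to $P\nu=0$ expresses $P\mathcal L\nu$ linearly through $(\mathcal LP)\nu$, $B(P,\nu)$ and $B(\nu,P)$. Since $\nu[0]=0$, the same estimates give $\nu=0$.

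Finally, $\frac d{dt}|\phi[t]|_E^2$ equals $2\int\phi_t\cdot f$ in case (W) and $2\int\phi_t\cdot(f-\phi_t)$ in case (H). The energy is therefore bounded on $[0,T]$, and the local result can be iterated. ∎

### B. Proof of Lemma 2

Statement (b) implies (a), because area is at most half the Dirichlet integral. It trivially implies (c).

Assume (c). Attach to the disc a collar on which $u$ is radially constant. Let $\xi$ be a cutoff equal to $1$ near the original disc and to $0$ near the new boundary, and let $u^\epsilon$ be a mollification of $u$. The maps $\Pi(u+\xi(u^\epsilon-u))$ are Lipschitz and converge to $u$ uniformly and in $H^1$. This gives (b).

Assume (a), and let $c$ be a null-homotopic $L$-Lipschitz loop with $L>0$. Mollifying and projecting gives a nearby smooth $2L$-Lipschitz loop $c_1$. The annulus $\Pi((1-s)c+sc_1)$ has Dirichlet integral at most $CL^2$, so it suffices to fill $c_1$.

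Take a Lipschitz filling of area at most $CL^2$. Attach a collar $\mathbb T\times[0,3]$, with outer boundary $s=0$, on which the map equals $c_1(x)$. Smooth the result as above, without changing it on $\{s\le2\}$. This gives a smooth disc $v$ of area at most $CL^2$.

Let $g_N$ be the metric of $N$, and let $g_0$ be any smooth metric on the disc. Let $\eta$ be a cutoff equal to $1$ on $\{s\le1\}$ and supported in $\{s\le2\}$. For small $\epsilon>0$, the metric
$$g=4\eta L^2(dx^2+ds^2)+(1-\eta)(v^*g_N+\epsilon g_0)$$
dominates $v^*g_N$ and has area at most $CL^2$. By uniformization, there is a conformal map $\varphi$ from this disc onto the unit disc that sends a point outside the collar to $0$. The map $v\circ\varphi^{-1}$ has Dirichlet integral at most $2\operatorname{Area}(g)$.

In the coordinate $e^{2\pi(ix-s)}$, Schwarz reflection extends $\varphi$ to a univalent function on the annulus with radii $e^{-2\pi}$ and $e^{2\pi}$. By Koebe's distortion theorem, the values of $|\varphi'|$ on the unit circle are comparable up to a universal constant. Their mean is $1$, so $\varphi^{-1}$ is $C$-Lipschitz on the circle. Interpolating linearly between a lift of this circle map and the identity restores the parametrization of $c_1$. This adds an annulus with Dirichlet integral at most $CL^2$, and (b) follows. ∎

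### C. Proof of Lemma 3

Write $W=W_z$. In case (W), $\mathcal LW$ is normal to $N$ and $\partial_\pm W$ is tangent. We obtain the classical identity $\partial_\mp|\partial_\pm W|^2=0$ (see [2]). Thus $|\partial_\pm W|(t,x)=g_\pm(x\pm t)$, where $g_\pm$ vanishes outside $[0,1]$ modulo $T+2$. It follows that $|W[t]|_E\le|z|_E$, and that $\nabla W=0$ on $[1,T]\times[0,1]$. This gives (3).

In case (H), uniqueness shows that $W$ is even about $x=0$ and $x=1$. Hence $|W_x|\in H^1_0(0,1)$ for almost every $t$. Also $\big|\partial_x|W_x|\big|\le|P_WW_{xx}|=|W_t|$. With $E(t)=|W[t]|_E^2$, Poincaré's inequality gives
$$E'=-2\|W_t\|^2\le-2\pi^2E .$$
Therefore $E(t)\le e^{-2\pi^2t}E(0)$ and $\int_0^Te^t\|W_t\|^2\le\frac12E(0)+\frac12\int_0^Te^tE$. These two estimates imply (3). ∎

### D. Proof of Proposition 1

Let $L=|y|_E>0$, $W=W_y$ and $V=V_y$. Constants $C$ may depend on $a$ and $T$.

*Step 1: stopping $W$.* Put $\lambda=T/(3a)\ge1$. For $b\in(0,a)$, define
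$$\theta(x)=\lambda\max\{d(x)-b,0\},\qquad g(x)=W(\theta(x),x)\quad\text{on }\{\theta\le T\}.$$
For almost every $b$, the map $g$ is absolutely continuous, and $|g'|\le2\lambda|\nabla W|$ where $\theta>0$. By Fubini's theorem and (3),
$$\int_0^a\int_{0<\theta\le T}e^{\theta}|g'|^2\,dx\,db\le4\lambda\iint e^t|\nabla W|^2\le8\lambda L^2 .$$
We can therefore fix $b$ such that
$$\int_{0<\theta\le T}e^{\theta}|g'|^2\,dx\le3Ta^{-2}L^2.\tag{8}$$

Define $U(t,x)=W(\min\{t,\theta(x)\},x)$. On $\{d\le b\}$, it equals the initial loop at all times, so $U$ is continuous on $[0,T]\times\mathbb T$. It is of class $H^1$, and it equals $W$ on $\{d\ge4a\}$, where $\theta>T$. By (3) and (8),
$$|U[t]|_E^2\le(2+3Ta^{-2})L^2 .$$

*Step 2: shortening the loop inside $\omega$.* Let $I=[-2a,2a]\subset\mathbb T$ and $t^*=\theta(2a)\in(T/3,2T/3)$. On $I$, the map $U$ is independent of $t$ for $t\ge t^*$. Outside $I$, we have $U(t^*)=W(t^*)$.

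Let $\gamma:[0,\ell]\to N$ be the arclength parametrization of the null-homotopic loop $U(t^*)$, starting from $x=-2a$. Let $\ell'$ be the length of its part outside $I$. Then $\ell\le CL$ and $\ell'\le e^{1-T/3}L$.

On $I$, write $U(t^*)=\gamma\circ\sigma_0$, where $\sigma_0$ is arclength and runs from $0$ to $\ell-\ell'$. Let $\sigma_1$ be piecewise affine, with values $0,\ell,\ell-\ell'$ at $-2a,0,2a$. Redefine $U$ on $[2T/3,T]\times I$ in three stages:

- slide from $\gamma\circ\sigma_0$ to $\gamma\circ\sigma_1$ during $[2T/3,3T/4]$;
- contract the loop $\gamma\circ\sigma_1|_{[-2a,0]}$ during $[3T/4,5T/6]$;
- keep the resulting path fixed afterwards.

The endpoints of $I$ do not move. Use the contraction given by (F) if (F) holds, and any Lipschitz contraction otherwise. By (1), $M=\operatorname{ess\,sup}_t|U[t]|_E$ is finite, and $M\le CL$ under (F).

In case (W), Lemma 3 shows that $\ell'=0$ and that $U$ is constant on $[5T/6,T]\times\mathbb T$. In case (H), we have $\theta\ge T/3$ outside $I$. For $t\ge5T/6$, estimates (3) and (8) then give
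$$|U[t]|_E^2\le\Big(e^{2-5T/3}+3Ta^{-2}e^{-T/3}+\tfrac1{2a}e^{2-2T/3}\Big)L^2=:\eta_T^2L^2 .$$

*Step 3: smoothing.* Extend $U$ independently of $t$ outside $[0,T]$, and let $U^\epsilon$ be its space-time mollification. Then $|U^\epsilon[t]|_E\le M$. For $s\in(0,1)$, put $\zeta_s(t)=\zeta(t/s)$ and
$$\Psi=\chi W+(1-\chi)\big(\zeta_sV+(1-\zeta_s)U^\epsilon\big),\qquad\bar\phi_y=\Pi(\Psi).$$
Since $U=W$ on the support of $\chi$, and $U(0)=V(0)$, we have $\Psi\to U$ uniformly as $s,\epsilon\to0$. For small $s,\epsilon$, the map $\bar\phi_y$ is thus $N$-valued. It belongs to $X$ by Lemma 1(a), and it satisfies (a).

When $\Psi$ is differentiated, the term containing $\chi'$ tends to zero uniformly. In case (W) there is also the term $(1-\chi)\zeta_s'(V-U^\epsilon)$. For $t\le s$, we have $\|V(t)-U(t)\|\le s(L+M)$. Choosing $\epsilon$ so that $\sup|U-U^\epsilon|\le sL$, this term has norm at most $C(L+M)$. Hence $\sup_t|\bar\phi_y[t]|_E\le C(L+M)$, which proves (c).

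In case (W), $\bar\phi_y$ is constant near $t=T$. In case (H), $|\bar\phi_y[T]|_E\le2(e^{1-T}+\eta_T)L+o(1)$ as $s,\epsilon\to0$. So (b) holds with $\epsilon_T=3(e^{1-T}+\eta_T)$. ∎

### E. Proof of Theorem 1

Let $z\in\mathcal S$, $y\in\Gamma(z)$ and $\Phi=\Phi_{z,y}$. Outside the local mode,
$$\Upsilon(z,y)\le\delta\le\rho<|z|_E,\qquad |y|_E\le2|z|_E .$$

In the local mode, $\bar\phi_y=W_y=V_y\equiv p$, where $p=W_z(T,0)$. By (3), $\iint|\partial_tW_z|\le\sqrt2|z|_E$. Comparing each value with the spatial mean gives $|W_z-W_z(0,0)|\le(2+\sqrt2)|z|_E$. Similarly, $|V_z-V_z(0,0)|\le(2+T)|z|_E$. Since $V_z(0,0)=W_z(0,0)$,
$$\Upsilon(z,y)\le(13+T)|z|_E\le6T|z|_E\le r .$$

In every mode, the argument of $\Pi$ in (4) is therefore within distance $r$ of $N$. So $\Phi$ is $N$-valued, and $\Phi\in X$ by Lemma 1(a). By Proposition 1(a), $\Phi[0]=z$ and $\Phi=W_z$ on $\{d\ge5a\}$. Hence $\kappa_{z,y}$ vanishes outside $\omega$. By uniqueness, $\Phi$ is the solution of (2) with this control. In particular $\Phi[T]\in\mathcal S$, and solutions are complete.

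Only finitely many sets $\mathbb Q_k$ are used on $\{|z|_E\le R\}$. The maps $z\mapsto W_z,V_z$, and the point $p$ in the local mode, are Lipschitz on bounded sets. Together with Lemma 1(a), this proves (c).

Differentiating (4) gives
$$|\Phi[t]|_E\le2\big(|\bar\phi_y[t]|_E+2|z|_E+2|y|_E+C\,\Upsilon(z,y)\big).$$
Since each $\mathbb Q_k$ is finite, it follows that
$$\sup_t|\Phi[t]|_E\le K_0(|z|_E)\,|z|_E\tag{9}$$
for a nondecreasing function $K_0$. Under (F), Proposition 1(c) allows $K_0$ to be constant.

At $t=T$, the term containing $\zeta$ has vanished, so
$$|\Phi[T]|_E\le2\epsilon_T\big(2|y|_E+|z|_E\big)+2c_\chi\sup_x|W_z(T)-W_y(T)| .$$
Outside the local mode, the right side is at most $10\epsilon_T|z|_E+\rho/4$. In the local mode, the supremum is at most $|W_z[T]|_E$, so the right side is at most $2(1+c_\chi)\epsilon_T|z|_E$. In both situations,
$$|\Phi[T]|_E\le\tfrac12|z|_E.\tag{10}$$
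Inequalities (9) and (10) give (6) with $K=2K_0$, and they also give (b). In case (W), we have $\epsilon_T=0$. The state after one period is then in the local mode, and the state after two periods has zero energy. This proves (a).

For (d), let $z_j$ be the true state at time $jT$, and suppose that $|z_j|_E\le R$ and $\varepsilon\le1$. By (c), the controls generated by samples with $|\hat z|_E\le R+1$ are uniformly bounded in $L^2_{t,x}$. By Lemma 1(b), the true state stays within $C_R'\varepsilon$ of the nominal trajectory $\Phi_{\hat z,y}$ during the period. Thus (10) gives
$$|z_{j+1}|_E\le\tfrac12|z_j|_E+\big(\tfrac12+C_R'\big)\varepsilon .$$
If $(1+2C_R')\varepsilon\le R$, then $|z_{j+1}|_E\le R$, and the argument can be repeated. Iterating and using (9) proves (d). ∎

### F. Proof of Proposition 2

For a Lipschitz homotopy $H$ of paths, call $\sup_t\|H_x\|^2$ its *height* and $\int\|H_t\|\,dt$ its *cost*. Under concatenation, costs add and heights are combined by the maximum.

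*Step 1: setting up the induction.* Apply Lemma 2(b) to the boundary of the unit square. Every null-homotopic $L$-Lipschitz loop $c$ then has a Lipschitz contraction $u$ with
$$\iint|\nabla u|^2\le DL^2,$$
where $D$ depends only on $N$. We may also assume that $t\mapsto\|u_x(t)\|$ is continuous. To arrange this, extend $u$ independently of $t$ outside $[0,1]$, mollify in $t$, apply $\Pi$ and rescale time. This changes $D$ by a bounded factor.

Fix an integer $k$ with $\varepsilon:=D\sqrt{2/k}\le1/1600$, and put $A=4(\sqrt D+3+28\cdot2^{k/2})$. We claim that $c$ has a Lipschitz contraction with
$$\|H_x(t)\|\le AL,\qquad\|H_t(t)\|\le AL\qquad\text{for almost every }t.\tag{11}$$
This implies (F). For $L\le r$, the map $\Pi((1-t)c+tc(0))$ satisfies (11). By induction over the ranges $L\le2^nr$, we may assume the claim for all Lipschitz constants up to $L/2$. Rescaling $N$, we may also assume that $L=1$.

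Extend $u$ by the base point to $1\le x\le2$. We first construct a homotopy of paths on $[0,2]$.

*Step 2: the strips of high energy.* Let $\alpha(t)=\|u_x(t)\|^2$. Since $\sum_{i=1}^k2^i|\{\alpha>2^i\}|\le2\int\alpha\le2D$, some $\Lambda\in\{2,4,\dots,2^k\}$ satisfies
$$\Lambda\,|\{\alpha>\Lambda\}|\le2D/k .$$
Call a component $(t_0,t_1)$ of $\{\alpha>\Lambda\}$ *bad* if $\alpha$ reaches $2\Lambda$ on it. There are finitely many bad components, by uniform continuity. Each has $\alpha(t_0)=\alpha(t_1)=\Lambda$, because $\alpha(0)\le1$ and $\alpha(1)=0$.

For a bad component, put
$$h=t_1-t_0,\qquad\mu=\int_{t_0}^{t_1}\!\!\int|\nabla u|^2,\qquad w=(h\mu/\Lambda)^{1/2}.$$
By the Cauchy–Schwarz inequality,
$$\sum_{\rm bad}\Lambda w\le\Big(\sum\Lambda h\Big)^{1/2}\Big(\sum\mu\Big)^{1/2}\le\varepsilon.\tag{12}$$
We keep $u$ outside the bad components and replace it on each of them.

*Step 3: cutting a strip into cells.* Let $n=\lfloor1/(2w)\rfloor$, so that $2w\le1/n\le4w$. Put $x_0=0$ and $x_n=1$. For $0<j<n$, choose $x_j\in[j/n,j/n+w]$ such that the length $q_j$ of $u([t_0,t_1],x_j)$ satisfies
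$$q_j^2\le\frac hw\int_{j/n}^{j/n+w}\!\int_{t_0}^{t_1}|u_t|^2 .$$
This is possible by averaging and the Cauchy–Schwarz inequality. Set $q_0=q_n=0$. Then
$$w\le x_j-x_{j-1}\le5w,\qquad\sum_jq_j^2\le h\mu/w=\Lambda w .$$

Let $b_j$ and $e_j$ be the lengths of $u(t_0,\cdot)$ and $u(t_1,\cdot)$ on $[x_{j-1},x_j]$. Both $\sum b_j^2$ and $\sum e_j^2$ are at most $5\Lambda w$.

Let $\gamma_j:[0,\ell_j]\to N$ be the arclength parametrization of $u$ on the boundary of the cell $[t_0,t_1]\times[x_{j-1},x_j]$. It starts at $(t_1,x_{j-1})$ and passes through $(t_0,x_{j-1})$, $(t_0,x_j)$ and $(t_1,x_j)$, in that order. This loop is null-homotopic, and $\ell_j=q_{j-1}+b_j+q_j+e_j$. Therefore
$$\sum_j\ell_j^2\le48\Lambda w\le48\varepsilon.\tag{13}$$
In particular, $\ell_j\le1/2$, so the induction hypothesis applies to each $\gamma_j$.

*Step 4: crossing the strip.* We pass from $u(t_0,\cdot)$ to $u(t_1,\cdot)$ in four moves. Let $S_j=[x_{j-1},x_{j-1}+w/2]$.

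*(i) Inserting the loops.* On $[x_{j-1},x_j]$, we have $u(t_0,\cdot)=\gamma_j\circ\sigma_0$, where $\sigma_0$ increases by arclength from $q_{j-1}$ to $q_{j-1}+b_j$. Let $\sigma_1$ be piecewise affine, with values $0,\ell_j,\ell_j-e_j$ at $x_{j-1},x_{j-1}+w/2,x_j$. Perform the slides from $\sigma_0$ to $\sigma_1$ in all cells simultaneously.

At time $s$, the two cells adjacent to $x_j$ both give the point at arclength $sq_j$ along $u([t_0,t_1],x_j)$, measured from $t_0$. The slides therefore fit together. By (1) and (13), the height is at most $\max\{\Lambda,4\sum\ell_j^2/w\}\le192\Lambda$. The cost is at most $(5w\sum\ell_j^2)^{1/2}\le16\Lambda w$. The resulting path $c_1$ runs through $\gamma_j$ at constant speed on $S_j$.

*(ii) Making room.* Let $\Delta=8\sum\ell_j^2\le384\Lambda w\le1$. For $s\in[0,1]$, let $\psi_s$ be the increasing piecewise affine map with $\psi_s(0)=0$, with slope $1+16s\ell_j^2/w$ on $S_j$, and with slope $1$ elsewhere. Use the homotopy $c_1\circ\psi_s^{-1}$.

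Since $\partial_x\psi_s\ge1$ and $0\le\partial_s\psi_s\le\Delta$, its height is at most $192\Lambda$ and its cost is at most $14\sqrt\Lambda\,\Delta$. It is constant for $x\ge1+\Delta$, so it fixes the endpoint $x=2$. The loop $\gamma_j$ now occupies an interval of width $w_j=w/2+8\ell_j^2$. Its *load* $\omega_j=\ell_j^2/w_j$ is at most $1/8$.

*(iii) Contracting in parallel.* Take a contraction of $\gamma_j$ satisfying (11), and dilate both of its variables by $w_j$. It lasts a time $w_j$. While it runs, it contributes at most $A^2\omega_j$ to each of $\|H_x\|^2$ and $\|H_t\|^2$.

Start these contractions in order, each as soon as the total load of those still running is at most $1/8$. The total load never exceeds $1/4$, and it exceeds $1/8$ until the last contraction starts. That start therefore occurs no later than $8\sum\omega_jw_j=\Delta$. The whole move lasts at most $\Delta+\max_jw_j\le769\Lambda w$. Its height is at most $192\Lambda+A^2/4$, and its cost is at most $385A\Lambda w$.

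*(iv) Restoring the parametrization.* Undo the dilation in (ii), with the same bounds. On the $j$th cell, the path is now $\gamma_j\circ\sigma_2$, where $\sigma_2=\ell_j$ on $S_j$ and $\sigma_2=\sigma_1$ elsewhere. Also $u(t_1,\cdot)=\gamma_j\circ\sigma_3$, where $\sigma_3$ decreases by arclength from $\ell_j$ to $\ell_j-e_j$. The functions $\sigma_2$ and $\sigma_3$ agree at both ends of the cell. Slide from one to the other, with the same bounds as in (i).

*Step 5: closing the induction.* Outside the bad components, $u$ has height at most $2\Lambda$ and total cost at most $\sqrt D$. By (12), the modified homotopy has
$$\text{height}\le192\Lambda+A^2/4,\qquad\text{cost}\le\sqrt D+2+28\sqrt\Lambda+A/4 .$$
Replace $x$ by $2x$ to return to $[0,1]$. This doubles the height and does not increase the cost. Precede the result by the slide from $c(x)$ to $c(\min\{2x,1\})$, which has height at most $2$ and cost at most $1$.

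By the choice of $A$, we obtain a Lipschitz contraction of $c$ with height at most $A^2$ and cost at most $A/2$. Parametrize it by $t\in[0,1]$, and introduce the new time
$$s(t)=Z^{-1}\int_0^t\big(\|H_t\|+A/2\big),$$
where $Z\le A$ is chosen so that $s(1)=1$. This change of time is bi-Lipschitz and gives $\|H_s\|\le Z\le A$. Thus (11) holds. ∎

### G. Proof of Theorem 2

Proposition 2 and Theorem 1(b) show that (i) implies (ii). Integration in time shows that (ii) implies (iii).

Assume (iii). Let $c$ be a null-homotopic $L$-Lipschitz loop with $L>0$, and take $z_0=(c,0)$. The corresponding solution satisfies $\iint|\nabla\phi|^2\le CL^2$. There is therefore a time $t_1$ with $|\phi[t_1]|_E\le\min\{r,L\}$. Put $p=\phi(t_1,0)$.

Continue $\phi|_{[0,t_1]}$ by $\Pi((1-s)\phi(t_1)+sp)$ for $s\in[0,1]$, and then by the constant $p$. This gives a continuous map on $[0,\infty)\times\mathbb T$ with Dirichlet integral at most $CL^2$. The conformal change of variables $e^{2\pi(ix-t)}$ turns it into a continuous $H^1$ disc bounded by $c$, with the same Dirichlet integral. Lemma 2 gives (i). ∎

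### H. Proof of Theorem 3

Assume (i), and let $c$ be a null-homotopic $L$-Lipschitz loop. Take a contraction $H$ through loops of length at most $CL$. By uniform continuity, we can choose $n\ge2L/r$ so that all arcs $H(t,[j/n,(j+1)/n])$ have intrinsic diameter less than the convexity radius of $N$.

Let $g_t$ be the geodesic polygon with vertices $H(t,j/n)$, parametrized at constant speed. It is $CL$-Lipschitz and depends continuously on $t$, and $g_1$ is constant. Let $\tilde g_0$ be the polygon $g_0$ parametrized so that it passes through $c(j/n)$ at time $j/n$, at constant speed on each side. It is $L$-Lipschitz and within distance $r$ of $c$.

Join $c$ to $\tilde g_0$ by $\Pi((1-s)c+s\tilde g_0)$, slide from $\tilde g_0$ to $g_0$, and then follow $g_t$. This proves (F) in case (H), and Theorem 1(b) gives (ii). Clearly (ii) implies (iii).

Assume (iii). Let $c$ be a null-homotopic loop of length $L$, parametrized at constant speed, and let $\phi$ be the controlled solution starting from $c$. Fix a nonzero smooth function $\eta$ supported outside $\bar\omega$. On its support, $\phi_t\cdot\phi_{xx}=|\phi_t|^2$, so
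$$\frac d{dt}\int\eta^2|\phi_x|^2=-2\int\eta^2|\phi_t|^2-4\int\eta\eta'\,\phi_x\cdot\phi_t\le-\int\eta^2|\phi_t|^2+4\int\eta'^2|\phi_x|^2 .$$
Multiply by $e^{\beta t}$, integrate, and use $\|\phi_x(t)\|\le Ce^{-\beta t}L$. This gives
$$\int_0^\infty\!\!\int e^{\beta t}\eta^2|\phi_t|^2\,dx\,dt\le CL^2 .$$
By averaging in $x$ and the Cauchy–Schwarz inequality, there is a point $x_0$ whose track $t\mapsto\phi(t,x_0)$ has total length at most $CL$.

Let $\alpha_t$ be the path that follows $c$ from $c(0)$ to $c(x_0)$ and then follows this track up to time $t$. Consider the loop that runs along $\alpha_t$, goes once around $\phi(t,\cdot)$ from $x_0$, and returns along $\alpha_t$. These loops are based at $c(0)$, vary continuously with $t$, and have length at most $CL$.

The loop at $t=0$ is obtained from $c$ by inserting a back-and-forth copy of $\alpha_0$, which can be done through loops of length at most $3L$. For large $t$, the loop $\phi(t,\cdot)$ has length less than $r$. We contract it using $\Pi$, and then retract $\alpha_t$ along itself. Thus $c$ has a contraction through loops of length at most $CL$, which is (i). ∎

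## REFERENCES

[1] J. Eells and J. H. Sampson, "Harmonic mappings of Riemannian manifolds," *Amer. J. Math.*, vol. 86, 1964.

[2] M. Keel and T. Tao, "Local and global well-posedness of wave maps on $\mathbb R^{1+1}$ for rough data," *Int. Math. Res. Notices*, 1998.

[3] J. Krieger and S. Xiang, "Semi-global controllability of a geometric wave equation," arXiv:2205.00915.

[4] J.-M. Coron, J. Krieger, and S. Xiang, "Global controllability and stabilization of the wave maps equation from a circle to a sphere," arXiv:2307.08329.

[5] J.-M. Coron and S. Xiang, "Global controllability to harmonic maps of the heat flow from a circle to a sphere," arXiv:2402.08990.

[6] J.-M. Coron, J. Krieger, and S. Xiang, "Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy," arXiv:2509.12779.

[7] R. Goebel, R. G. Sanfelice, and A. R. Teel, *Hybrid Dynamical Systems: Modeling, Stability, and Robustness*. Princeton University Press, 2012.

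[8] C. Prieur, R. Goebel, and A. R. Teel, "Hybrid feedback control and robust stabilization of nonlinear systems," *IEEE Trans. Automat. Control*, vol. 52, 2007.

[9] E. D. Sontag, "Clocks and insensitivity to small measurement errors," *ESAIM Control Optim. Calc. Var.*, vol. 4, 1999.

[10] C. G. Mayhew and A. R. Teel, "Synergistic hybrid feedback for global rigid-body attitude tracking on $SO(3)$," *IEEE Trans. Automat. Control*, vol. 58, 2013.

[11] M. Wang and A. Tayebi, "Hybrid nonlinear observers for inertial navigation using landmark measurements," arXiv:1906.04689.

[12] M. R. Bridson, "The geometry of the word problem," in *Invitations to Geometry and Topology*. Oxford University Press, 2002.

[13] T. R. Riley, "Filling functions," arXiv:math/0603059.

[14] A. Lytchak, S. Wenger, and R. Young, "Dehn functions and Hölder extensions in asymptotic cones," *J. Reine Angew. Math.*, vol. 763, 2020.

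[15] M. R. Bridson and T. R. Riley, "Free and fragmenting filling length," *J. Algebra*, vol. 307, 2007.

[16] P. Papasoglu, "On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality," *J. Differential Geom.*, vol. 44, 1996.

[17] R. L. Graham, "Bounds for certain multiprocessing anomalies," *Bell Syst. Tech. J.*, vol. 45, 1966.
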